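\documentclass{amsart}

\usepackage{amssymb}
\usepackage{dsfont}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathds{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The positive density Lieb-Thirring inequality]{Improved constants in the positive density Lieb-Thirring inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In every dimension $d\geq2$, the kinetic energy needed to change the density of an ideal Fermi gas is at least $1/\pi$ times its semi-classical value. The energy shift caused by a potential, beyond first order, is at most $\pi$ times its semi-classical value. For weak perturbations both factors tend to $1$, uniformly in the shape of the perturbation. The semi-classical constant is valid for all perturbations if and only if it is valid in the usual Lieb-Thirring inequality.
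\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An ideal Fermi gas resists any change of its density, because the exclusion principle sends displaced particles to states of higher energy. Semi-classical theory predicts the cost of such a change. We ask here what fraction of this cost the quantum system is certain to pay.

In the vacuum, the relevant estimate is the Lieb-Thirring inequality~\cite{LT}. It states that every operator $0\leq\gamma\leq1$ on $L^2(\R^d)$, with density $\rho_\gamma(x)=\gamma(x,x)$, satisfies
\begin{equation}\label{eq:LT}
\tr(-\Delta)\gamma\geq r\,K_{\rm sc}(d)\int_{\R^d}\rho_\gamma^{1+\frac2d},
\qquad
K_{\rm sc}(d)=\frac d{d+2}\left(\frac{d(2\pi)^d}{|S^{d-1}|}\right)^{\frac2d},
\end{equation}
for some $0<r\leq1$. Lieb and Thirring conjectured that $r=1$ for $d\geq3$. After a series of improvements, among them~\cite{DLL,FHJN}, Read and Schulz~\cite{RS} have obtained $r=(3/4)^{1/d}$ in all dimensions. The preprint~\cite{CDL} announces new sharp inequalities in higher dimensions, including a refined kinetic energy bound for large $d$.

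Frank, Lewin, Lieb and Seiringer~\cite{FLLS1,FLLS2} found the counterpart of~\eqref{eq:LT} for a Fermi sea of constant density $\rho_0>0$. Let $\cT(Q)$ be the kinetic energy of a perturbation $Q$ of the sea, measured from the Fermi level, and let $\rho_Q$ be the change of density. Let $-\cE(V)$ be the energy shift caused by a potential $V$, with the first-order term removed. They proved that, for $d\geq2$,
\begin{equation}\label{eq:FLLS}
\cT(Q)\geq r_d\,\cT_{\rm sc}(\rho_Q)
\qquad\text{and}\qquad
\cE(V)\leq\tilde r_d\,\cE_{\rm sc}(V),
\end{equation}
where $\cT_{\rm sc}$ and $\cE_{\rm sc}$ are the semi-classical expressions recalled in Section~\ref{sec:results}. They also showed that no such bounds hold for $d=1$. From now on $r_d$ and $\tilde r_d$ denote the best constants in~\eqref{eq:FLLS}. The estimates given in~\cite{FLLS1} are
$$r_2\geq0.04493,\qquad r_3\geq0.1279,\qquad \tilde r_2\leq22.25,\qquad \tilde r_3\leq21.85,$$
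and the problem of improving them was posed in~\cite{FLLS2}. We know of no later improvement. A bound~\eqref{eq:LT} with $r<1$ cannot be used directly, since it makes an error proportional to the volume of the sea.

\medskip

Our \emph{main result} is that
\begin{equation}\label{eq:main}
r_d\geq\frac1\pi\simeq0.318
\qquad\text{and}\qquad
\tilde r_d\leq\pi
\qquad\text{for all }d\geq2.
\end{equation}
We then examine whether the constants can be taken equal to $1$. For perturbations of small amplitude we prove that they tend to $1$, uniformly in the extent and the regularity of the perturbation. For arbitrary amplitudes we prove that $r_d=1$ holds if and only if~\eqref{eq:LT} holds with $r=1$. Every dimension in which the Lieb-Thirring conjecture is established, in~\cite{CDL} or elsewhere, thus inherits the sharp inequality at positive density. We do not prove that conjecture, nor do we use~\cite{CDL}, and the constants in~\eqref{eq:main} are not optimal.

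As in~\cite{FLLS2}, we split $Q$ into blocks with respect to the Fermi sea. The new ingredient is the treatment of the diagonal blocks. In two dimensions, the integral of the squared density of a block is the integral of its overlaps with its own translates in momentum space, and we bound each overlap directly. The smooth separation of high and low energies used for this is in the spirit of~\cite{Rumin,FHJN}. Higher dimensions are reached by the lifting method of Laptev and Weidl~\cite{LW}.

\medskip

Section~\ref{sec:results} contains the definitions and the precise statements. We prove~\eqref{eq:main} in Section~\ref{sec:proof-main}, treat weak perturbations in Section~\ref{sec:proof-weak}, and compare with the vacuum in Section~\ref{sec:proof-sharp}.

\section{Statement of the main results}\label{sec:results}

Throughout the paper $d\geq2$ and $\mu>0$. The Fermi sea and its density are
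$$\Pi^-=\1(-\Delta\leq\mu),\qquad \rho_0=\frac\sigma d\,\mu^{\frac d2},\qquad\text{where}\quad \sigma:=\frac{|S^{d-1}|}{(2\pi)^d}.$$
Thus $\mu=(1+2/d)K_{\rm sc}(d)\rho_0^{2/d}$. We put $\Pi^+=1-\Pi^-$ and write $Q^{+-}=\Pi^+Q\Pi^-$, and similarly for the other three blocks.

\subsection{Lower bound on the relative kinetic energy}

Let $\cK$ be the set of self-adjoint operators $Q$ on $L^2(\R^d)$ such that $-\Pi^-\leq Q\leq\Pi^+$ and
$$\cT(Q):=\tr|-\Delta-\mu|^{\frac12}\big(Q^{++}-Q^{--}\big)|-\Delta-\mu|^{\frac12}<\infty.$$
This quantity is called $\tr_0(-\Delta-\mu)Q$ in~\cite{FLLS2}. It equals $\tr(-\Delta-\mu)Q$ when the latter operator is trace-class. By~\cite[Thm.~2.1]{FLLS2}, every $Q\in\cK$ has a density $\rho_Q\geq-\rho_0$. For $\rho\geq-\rho_0$, the semi-classical energy is
$$\cT_{\rm sc}(\rho)=K_{\rm sc}(d)\int_{\R^d}\left((\rho_0+\rho)^{1+\frac2d}-\rho_0^{1+\frac2d}-\frac{d+2}d\rho_0^{\frac2d}\rho\right)dx,$$
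and its integrand is non-negative.

\begin{theorem}[Density version]\label{thm:rho}
For every $d\geq2$ and $Q\in\cK$,
\begin{equation}\label{eq:rho}
\boxed{\cT(Q)\geq\frac1\pi\,\cT_{\rm sc}(\rho_Q)}
\end{equation}
and
\begin{equation}\label{eq:rho2}
\cT(Q)\geq\pi\,\cT_{\rm sc}(\rho_Q/\pi).
\end{equation}
\end{theorem}

For $d=2$ we have $K_{\rm sc}(2)=2\pi$, and both inequalities read $\cT(Q)\geq2\int\rho_Q^2$. For $d\geq3$ the second one is better at large densities.

\begin{remark}\rm
The constants are the same for $q$ spin states. Indeed, the partial trace of $Q$ over the spin, divided by $q$, belongs to $\cK$ and has energy $\cT(Q)/q$ and density $\rho_Q/q$.
\end{remark}

\subsection{Energy shift caused by an external potential}

For a real-valued $V\in L^2(\R^d)\cap L^{1+d/2}(\R^d)$ we set
\begin{equation}\label{eq:defE}
\cE(V):=\sup_{Q\in\cK}\left(-\cT(Q)-\int_{\R^d}V\rho_Q\right).
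\end{equation}
According to~\cite[Thm.~2.3]{FLLS2}, the supremum is attained at $Q_V=\1(-\Delta+V\leq\mu)-\Pi^-$, and $-\cE(V)$ is the relative total energy $\tr_V(-\Delta-\mu+V)Q_V$ of that paper. The same Legendre transform, applied to $\cT_{\rm sc}$, gives
$$\cE_{\rm sc}(V)=L_{\rm sc}(d)\int_{\R^d}\left((V-\mu)_-^{1+\frac d2}-\mu^{1+\frac d2}+\frac{d+2}2\mu^{\frac d2}V\right)dx,\qquad L_{\rm sc}(d)=\frac{2\sigma}{d(d+2)},$$
where $t_\pm=\max(\pm t,0)$.

\begin{theorem}[Potential version]\label{thm:V}
For every $d\geq2$ and every real-valued $V\in L^2(\R^d)\cap L^{1+d/2}(\R^d)$,
\begin{equation}\label{eq:V}
\boxed{0\leq\cE(V)\leq\pi\,\cE_{\rm sc}(V).}
\end{equation}
\end{theorem}

\subsection{Weak perturbations}

The linear response of the sea is described by the Lindhard function, which can be written as
\begin{equation}\label{eq:Psi}
\Psi_d(k)=\frac\sigma4\int_0^1\big(1-t(1-t)|k|^2\big)_+^{\frac d2-1}\,dt.
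\end{equation}
Here and below, $c_+^0$ means $\1(c\geq0)$. For a \emph{fixed} $V\in L^1\cap L^\infty$ it is known~\cite[Thm.~2.5]{FLLS2} that
\begin{equation}\label{eq:second}
\lim_{t\to0}t^{-2}\cE(tV)=\mu^{\frac d2-1}\int_{\R^d}\Psi_d(k/\sqrt\mu)\,|\widehat V(k)|^2\,dk,
\end{equation}
with the unitary Fourier transform. The next theorem shows that the corresponding upper bound is uniform in $V$.

\begin{theorem}[Uniform second-order bound]\label{thm:weak}
For every $d\geq2$ and $\delta>0$ there is an $\epsilon=\epsilon(d,\delta)>0$ such that
\begin{equation}\label{eq:weak}
\cE(V)\leq\mu^{\frac d2-1}\int_{\R^d}\big(\Psi_d(k/\sqrt\mu)+\delta\big)|\widehat V(k)|^2\,dk
\end{equation}
for all real-valued $V\in L^2(\R^d)$ with $\|V\|_\infty\leq\epsilon\mu$.
\end{theorem}

\begin{corollary}[Semi-classical constant at small amplitude]\label{cor:weak}
For every $d\geq2$ and $\delta>0$ there is an $\epsilon>0$ such that
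\begin{align}
\cE(V)&\leq(1+\delta)\,\cE_{\rm sc}(V)&&\text{if $V\in L^2(\R^d)$ and $\|V\|_\infty\leq\epsilon\mu$},\label{eq:corV}\\
\cT(Q)&\geq(1-\delta)\,\cT_{\rm sc}\big(\rho_Q\1(|\rho_Q|\leq\epsilon\rho_0)\big)&&\text{for all $Q\in\cK$}.\label{eq:corrho}
\end{align}
If $d\geq3$ and $|\{V\neq0\}|\leq v\mu^{-d/2}$, then~\eqref{eq:corV} holds with $\delta=0$, for some $\epsilon>0$ depending only on $d$ and $v$.
\end{corollary}

The factor in~\eqref{eq:corV} cannot be smaller than $1$, as one sees from~\eqref{eq:second} by concentrating $\widehat V$ near the origin.

\subsection{The sharp constant}

By scaling, $r_d$ does not depend on $\mu$. We denote by $K_{\rm GN}\simeq5.85$ the infimum of $\int|\nabla u|^2/\int|u|^4$ over $u\in H^1(\R^2)$ with $\|u\|_2=1$. It is the value conjectured in~\cite{LT} for the best constant $rK_{\rm sc}(2)$ in~\eqref{eq:LT}.

\begin{theorem}[Comparison with the vacuum]\label{thm:sharp}
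\leavevmode
\begin{enumerate}
\item[(i)] We have $r_d=1$ if and only if~\eqref{eq:LT} holds in dimension $d$ with $r=1$. In that case $\tilde r_d=1$ as well.
\item[(ii)] In dimension two, $2\leq r_2K_{\rm sc}(2)<K_{\rm GN}<K_{\rm sc}(2)$.
\end{enumerate}
\end{theorem}

Thus, for $d\geq3$, the conjecture of Lieb and Thirring is equivalent to its positive density version. For $d=2$ the positive density version is false.

\section{Kinetic energy and potential inequalities: Proof of Theorems~\ref{thm:rho} and~\ref{thm:V}}\label{sec:proof-main}

\subsection{Preliminaries}

We write $\widehat A(p,p')$ for the kernel of an operator $A$ in momentum space, and $\|A\|_2$ for its Hilbert-Schmidt norm. As observed in~\cite{FLLS2}, the inequality $(\Pi^-+Q)^2\leq\Pi^-+Q$ can be rewritten as
\begin{equation}\label{eq:constraint}
Q^2\leq Q^{++}-Q^{--}.
\end{equation}

Let $\cD\subset\cK$ be the set of finite sums $Q=\sum_{i,j}c_{ij}|u_i\rangle\langle u_j|$ with the following properties. The $u_i$ are orthonormal, each $\widehat u_i$ belongs to $C_c^\infty(\{|p|^2>\mu\})$ or to $C_c^\infty(\{|p|^2<\mu\})$, and
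\begin{equation}\label{eq:Ppm}
-P^-\leq Q\leq P^+,
\end{equation}
where $P^\pm$ projects onto the span of those $u_i$ that lie in the range of $\Pi^\pm$.

\begin{lemma}[Reduction to smooth states]\label{lem:smooth}
It suffices to prove~\eqref{eq:rho}, \eqref{eq:rho2}, or any bound $\cT(Q)\geq r\,\cT_{\rm sc}(\rho_Q)$, for $Q\in\cD$. The supremum in~\eqref{eq:defE} can be restricted to $\cD$.
\end{lemma}

\begin{proof}
By~\cite[Lemma~3.2]{FLLS2}, for $Q\in\cK$ there are finite rank operators $Q_n\in\cK$, with range in $H^2(\R^d)$, such that $\cT(Q_n)\to\cT(Q)$ and $\rho_{Q_n}\to\rho_Q$ in $L^1_{\rm loc}$. Expand $Q_n$ in orthonormal bases of the two spaces $\Pi^\pm{\rm Ran}\,Q_n$. Compressing $-\Pi^-\leq Q_n\leq\Pi^+$ to their sum gives~\eqref{eq:Ppm}. We keep the coefficients and approximate these bases in $H^1$ by orthonormal systems of the required type. Hence we may assume $Q_n\in\cD$.

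The first claim now follows from Fatou's lemma. By~\eqref{eq:FLLS}, the densities $\rho_{Q_n}$ are bounded in $L^2+L^{1+2/d}$. Therefore $\int V\rho_{Q_n}\to\int V\rho_Q$, which gives the second claim.
\end{proof}

The next lemma is an instance of Feynman's parametrization.

\begin{lemma}[The Lindhard integral]\label{lem:Lindhard}
Let $n\geq2$, $k\in\R^n$ and $c_0,c_1\geq0$. Put $e_0(\xi)=|\xi|^2-c_0$, $e_1(\xi)=|\xi+k|^2-c_1$ and $c_t=(1-t)c_0+tc_1-t(1-t)|k|^2$. Then
$$\int_{\{e_0e_1<0\}}\frac{d\xi}{|e_0|+|e_1|}\leq\frac{|S^{n-1}|}2\int_0^1(c_t)_+^{\frac n2-1}\,dt.$$
For $n=2$ the right side is at most $\pi$.
\end{lemma}

\begin{proof}
We have $e_t:=(1-t)e_0+te_1=|\xi+tk|^2-c_t$. At a point where $e_0e_1<0$,
$$\frac1{|e_0|+|e_1|}=\lim_{s\downarrow0}\frac1{2s}\int_0^1\1(|e_t|<s)\,dt.$$
Moreover,
$$\frac1{2s}\big|\{\xi:|e_t(\xi)|<s\}\big|=\frac{|S^{n-1}|}{4s}\int_{c_t-s}^{c_t+s}c_+^{\frac n2-1}\,dc\leq\frac{|S^{n-1}|}2(c_t+s)_+^{\frac n2-1}.$$
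We conclude by Fatou's lemma in $\xi$ and dominated convergence in $t$.
\end{proof}

To pass from the vacuum to positive density, we repeat a perturbation periodically. The same device is used in~\cite{FGL} to compare the usual and the periodic Lieb-Thirring constants.

Let $\tau_a$ be the translation by $a$, and let $Q\in\cD$. Since the $u_i$ are Schwartz functions, Schur's test shows that the Gram matrix of $(\tau_au_i)_{a\in\ell\Z^d,\,i}$ tends to the identity in norm as $\ell\to\infty$. For $0<\theta<1$ and all large $\ell$ we therefore have $\theta\sum_a\tau_aP^\pm\tau_a^*\leq\Pi^\pm$. By~\eqref{eq:Ppm},
\begin{equation}\label{eq:copies}
0\leq\Pi^-+\theta\sum_{a\in A}\tau_aQ\tau_a^*\leq1\qquad\text{for all finite }A\subset\ell\Z^d.
\end{equation}

\begin{lemma}[Adding a background]\label{lem:background}
Let $n\geq1$, $s>1$, $b\geq0$, $\kappa>0$ and $M\in\{1,\infty\}$. Assume that
\begin{equation}\label{eq:vac}
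\tr(-\Delta)G+b\tr G^2\geq\kappa\int_{\R^n}\rho_G^s
\end{equation}
for all $0\leq G\leq M$ with kernel in $C_c^\infty(\R^{2n})$. Let $m\geq0$ be a bounded function of compact support such that
\begin{equation}\label{eq:equality}
\int_{\R^n}m\,\frac{dp}{(2\pi)^n}=\rho_0,\qquad\int_{\R^n}\big(|p|^2m+bm^2\big)\frac{dp}{(2\pi)^n}=\kappa\rho_0^s.
\end{equation}
Let $B$ be a self-adjoint finite rank operator with Schwartz kernel. Assume that, for each $0<\theta<1$ and all large $\ell$,
\begin{equation}\label{eq:admissible}
0\leq m(-i\nabla)+\theta\sum_{a\in A}\tau_aB\tau_a^*\leq M\qquad\text{for all finite }A\subset\ell\Z^n.
\end{equation}
Then
\begin{equation}\label{eq:background}
\tr\big(-\Delta+2b\,m(-i\nabla)\big)B+b\tr B^2\geq\kappa\int_{\R^n}\big((\rho_0+\rho_B)^s-\rho_0^s\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the operator in~\eqref{eq:admissible} with $A=\ell\Z^n$. It satisfies $0\leq G\leq M$ and has a smooth kernel. The functions $\rho_G$ and
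$$f(x)=\nabla_x\cdot\nabla_{x'}G(x,x')\big|_{x'=x}+b\int_{\R^n}|G(x,x')|^2\,dx'$$
are bounded and $\ell\Z^n$-periodic. Take $\chi\in C_c^\infty(\R^n)$ with $0\leq\chi\leq1$, put $\chi_L=\chi(\cdot/L)$, and apply~\eqref{eq:vac} to $\chi_LG\chi_L$. This gives
$$\int\chi_L^2f+O(L^{n-1})\geq\kappa\int\chi_L^{2s}\rho_G^s.$$
We divide by $L^n$, let $L\to\infty$, and then let $\chi$ tend to the indicator function of a cube. The result is $\int_Cf\geq\kappa\int_C\rho_G^s$, where $C=[-\ell/2,\ell/2)^n$. Unfolding the sums over $a$ and using~\eqref{eq:equality}, we can write it as
\begin{multline*}
\theta\tr\big(-\Delta+2b\,m(-i\nabla)\big)B+b\,\theta^2\sum_{a\in\ell\Z^n}\tr(B\tau_aB\tau_a^*)\\
\geq\kappa\int_C\bigg(\Big(\rho_0+\theta\sum_{a\in\ell\Z^n}\rho_B(x-a)\Big)^s-\rho_0^s\bigg)dx.
\end{multline*}
The kernel of $B$ decays rapidly, so the terms with $a\neq0$ disappear as $\ell\to\infty$. Finally we let $\theta\to1$.
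\end{proof}

\subsection{Proof of Theorem~\ref{thm:rho}: the density version}

Let $Q\in\cD$. We write $x=(y,z)$ and $p=(\xi,\eta)$, with $y,\xi\in\R^2$ and $z,\eta\in\R^{d-2}$. For $d=2$ the variables $z$ and $\eta$ are absent. Put
$$e(p)=|\xi|^2-(\mu-|\eta|^2)_+.$$
Then $|p|^2-\mu=e(p)+(|\eta|^2-\mu)_+$, and $\Pi^\pm$ is multiplication by $\1(\pm e>0)$ in momentum space. With
$$X=Q^{++},\qquad Y=-Q^{--},\qquad Z=Q^{+-}+Q^{-+},$$
we have $0\leq X\leq\Pi^+$, $0\leq Y\leq\Pi^-$ and
\begin{equation}\label{eq:splitT}
\cT(Q)=E+E_\perp,\qquad E:=\tr|e|(X+Y),\qquad E_\perp:=\tr(|\eta|^2-\mu)_+Q\geq0.
\end{equation}

For an operator $A=\sum a_{ij}|u_i\rangle\langle u_j|$, we introduce the partial density
$$R_A(y)=\sum a_{ij}\,|u_i(y,\cdot)\rangle\langle u_j(y,\cdot)|,\qquad\|R_A\|^2:=\int_{\R^2}\|R_A(y)\|_2^2\,dy.$$
It is an operator on $L^2(\R^{d-2})$ with density $\rho_A(y,\cdot)$. For $d=2$ it is the number $\rho_A(y)$. Let $A_q=e^{iq\cdot y}Ae^{-iq\cdot y}$ for $q\in\R^2$. Plancherel's theorem and an expansion of the square give
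\begin{align}
(2\pi)^2\|R_A\|^2&=\iiint\left|\int_{\R^2}\widehat A(\xi+k,\eta;\xi,\eta')\,d\xi\right|^2dk\,d\eta\,d\eta'\label{eq:Planch}\\
&=\int_{\R^2}\tr(A^*A_q)\,dq.\label{eq:overlap}
\end{align}

\subsubsection*{Step 1. Estimate on the diagonal blocks}

\begin{lemma}\label{lem:diag}
For every $\lambda>0$,
\begin{equation}\label{eq:diag}
2\pi\|R_X\|^2\leq\frac\pi4\left(\frac1\lambda\tr|e|X+\lambda\tr|e|X^2\right).
\end{equation}
The same holds for $Y$.
\end{lemma}

\begin{proof}
We work in momentum space. Let $\Omega=\{e>0\}$; for $Y$ one takes $\Omega=\{e<0\}$ instead. In both cases, polar coordinates show that
\begin{equation}\label{eq:dos}
\int_{\R^2}\1_\Omega(\xi,\eta)\,g\big(|e(\xi,\eta)|\big)\,d\xi\leq\pi\int_0^\infty g(t)\,dt
\end{equation}
for all $\eta$ and all $g\geq0$.

Fix $q$, and let $e_q(\xi,\eta)=e(\xi-q,\eta)$ and $\Omega_q=\Omega+(q,0)$. Then $0\leq X\leq\1_\Omega$ and $0\leq X_q\leq\1_{\Omega_q}$. All functions in the rest of this proof, including the constant $1$, are defined on $\Omega\cap\Omega_q$ and extended by zero. On bounded real functions, consider
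$$\langle f,g\rangle={\rm Re}\tr(XfX_qg)={\rm Re}\tr\big(X^{\frac12}gX_q^{\frac12}\big)^*\big(X^{\frac12}fX_q^{\frac12}\big).$$
This bilinear form is symmetric and non-negative, and $\langle1,1\rangle=\tr(XX_q)$. For any two functions $a$ and $b$,
$$\langle1,1\rangle=\langle a,a\rangle+\langle b,b\rangle+2\langle1-a,1-b\rangle-\langle1-a-b,1-a-b\rangle.$$
We drop the last term. The bounds $X_q\leq1$ and $X\leq1$ give $\langle a,a\rangle\leq\tr a^2X$ and $\langle b,b\rangle\leq\tr b^2X_q$. Schwarz's inequality gives
$$2\langle1-a,1-b\rangle=2\,{\rm Re}\tr\big((1-b)X\,(1-a)X_q\big)\leq\|(1-b)X\|_2^2+\|(1-a)X_q\|_2^2.$$
Hence
\begin{equation}\label{eq:four}
\tr(XX_q)\leq\tr a^2X+\tr(1-b)^2X^2+\tr b^2X_q+\tr(1-a)^2X_q^2.
\end{equation}

We choose
$$a=\frac{e^2}{e^2+\lambda^2e_q^2},\qquad b=\frac{e_q^2}{e_q^2+\lambda^2e^2}.$$
After a translation of the momentum by $q$, the last two terms of~\eqref{eq:four} become the first two with $q$ replaced by $-q$. For fixed $p\in\Omega$, we deduce from~\eqref{eq:dos} and $\int_0^\infty(1+t^2)^{-2}dt=\pi/4$ that
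$$\int_{\R^2}a(p)^2\,dq\leq\frac{\pi^2}{4\lambda}|e(p)|,\qquad\int_{\R^2}(1-b)(p)^2\,dq\leq\frac{\pi^2\lambda}4|e(p)|.$$
Integrating~\eqref{eq:four} over $q$ and using~\eqref{eq:overlap}, we obtain
$$(2\pi)^2\|R_X\|^2\leq\frac{\pi^2}2\left(\frac1\lambda\tr|e|X+\lambda\tr|e|X^2\right),$$
which is~\eqref{eq:diag}.
\end{proof}

The operators $R_X(y)$ and $R_Y(y)$ are non-negative, so $\tr R_X(y)R_Y(y)\geq0$. Lemma~\ref{lem:diag} therefore yields
\begin{equation}\label{eq:step1}
2\pi\|R_X-R_Y\|^2\leq\frac{\pi\lambda}4\left(\frac E{\lambda^2}+E_1\right),\qquad E_1:=\tr|e|(X^2+Y^2).
\end{equation}

\subsubsection*{Step 2. Estimate on the off-diagonal blocks}

The kernel $\widehat Z(p,p')$ vanishes unless $e(p)e(p')<0$. We apply Schwarz's inequality, with the weight $|e(p)|+|e(p')|$, to the inner integral in~\eqref{eq:Planch}. Lemma~\ref{lem:Lindhard} with $n=2$ then gives
\begin{equation}\label{eq:step2}
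2\pi\|R_Z\|^2\leq\frac12\iint\big(|e(p)|+|e(p')|\big)|\widehat Z(p,p')|^2\,dp\,dp'=\tr|e|Z^2=:E_2.
\end{equation}

By~\eqref{eq:constraint} we have $E_1+E_2=\tr|e|Q^2\leq E$. Writing $\beta=\pi\lambda/4$, we get from~\eqref{eq:step1} and~\eqref{eq:step2}
\begin{align*}
2\pi\|R_Q\|^2&\leq(1+\beta^{-1})\,2\pi\|R_X-R_Y\|^2+(1+\beta)\,2\pi\|R_Z\|^2\\
&\leq(1+\beta)\big(\lambda^{-2}E+E_1+E_2\big)\leq(1+\beta)(1+\lambda^{-2})E.
\end{align*}
For $\lambda=8/5$ the last constant is $(1+2\pi/5)\cdot89/64$. It is smaller than $\pi$, because $\pi>445/142$. Consequently
\begin{equation}\label{eq:2D}
E\geq2\|R_Q\|^2.
\end{equation}

\subsubsection*{Step 3. The remaining $d-2$ variables}

We claim that every $Q\in\cD$ satisfies
\begin{equation}\label{eq:step3}
2\pi\|R_Q\|^2+E_\perp\geq\cT_{\rm sc}(\rho_Q).
\end{equation}
For $d=2$ this is an equality, so let $n=d-2\geq1$. Laptev and Weidl~\cite{LW} proved that, on $L^2(\R^n)$,
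$$\tr(-\Delta+U)_-^\nu\leq\iint\big(|\eta|^2+U(z)\big)_-^\nu\,\frac{dz\,d\eta}{(2\pi)^n}\qquad\text{for }\nu\geq\frac32.$$
We use this with $\nu=2$. Since $(2\pi)^{-2}\int_{\R^2}(|\xi|^2+t)_-\,d\xi=t_-^2/(8\pi)$, we find for $G\geq0$
$$\tr(-\Delta+U)G+2\pi\tr G^2\geq-\frac1{8\pi}\tr(-\Delta+U)_-^2\geq-L_{\rm sc}(d)\int_{\R^n}U_-^{1+\frac d2}.$$
The choice $U=-(1+2/d)K_{\rm sc}(d)\rho_G^{2/d}$ gives~\eqref{eq:vac} with $b=2\pi$, $s=1+2/d$, $\kappa=K_{\rm sc}(d)$ and $M=\infty$.

Let $m(\eta)=(\mu-|\eta|^2)_+/(4\pi)$. Then
$$m(\eta)=\int_{\R^2}\1(|p|^2<\mu)\frac{d\xi}{(2\pi)^2},\qquad2\pi m(\eta)^2=\int_{\R^2}|\xi|^2\,\1(|p|^2<\mu)\frac{d\xi}{(2\pi)^2}.$$
The two integrals in~\eqref{eq:equality} are thus the density and the kinetic energy density of the Fermi sea, and~\eqref{eq:equality} holds.

Fix $y$, take $A\subset\{0\}\times\ell\Z^n$ in~\eqref{eq:copies}, and test the lower bound there on a product $\varphi\otimes g$. Letting $\varphi$ tend to the Dirac mass at $y$, we obtain~\eqref{eq:admissible} for $B=R_Q(y)$. Since $|\eta|^2+4\pi m(\eta)=\mu+(|\eta|^2-\mu)_+$, Lemma~\ref{lem:background} gives
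\begin{multline*}
\tr(|\eta|^2-\mu)_+R_Q(y)+2\pi\tr R_Q(y)^2\\
\geq\int_{\R^n}\Big(K_{\rm sc}(d)\big((\rho_0+\rho_Q)^{1+\frac2d}-\rho_0^{1+\frac2d}\big)-\mu\rho_Q\Big)(y,z)\,dz.
\end{multline*}
Integration over $y$ proves~\eqref{eq:step3}.

\subsubsection*{Conclusion}

By~\eqref{eq:splitT} and~\eqref{eq:2D}, $\cT(Q)\geq2\|R_Q\|^2+E_\perp$. As $E_\perp\geq0$, this and~\eqref{eq:step3} imply~\eqref{eq:rho}. Applying~\eqref{eq:step3} to $Q/\pi\in\cD$ instead, we find
$$\cT(Q)\geq\pi\left(2\pi\|R_{Q/\pi}\|^2+\frac{E_\perp}\pi\right)\geq\pi\,\cT_{\rm sc}(\rho_Q/\pi),$$
which is~\eqref{eq:rho2}.\qed

\subsection{Proof of Theorem~\ref{thm:V}: the potential version}

The choice $Q=0$ in~\eqref{eq:defE} shows that $\cE(V)\geq0$. For $Q\in\cK$ we have $\rho_Q/\pi\geq-\rho_0$, so~\eqref{eq:rho2} gives
$$-\cT(Q)-\int V\rho_Q\leq\pi\left(-\cT_{\rm sc}(\rho_Q/\pi)-\int V\rho_Q/\pi\right)\leq\pi\,\cE_{\rm sc}(V).$$
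Taking the supremum over $Q$ proves~\eqref{eq:V}.\qed

\section{Weak perturbations: Proof of Theorem~\ref{thm:weak} and Corollary~\ref{cor:weak}}\label{sec:proof-weak}

By scaling we may take $\mu=1$. The low frequencies of $V$ act mainly in a thin shell around the Fermi sphere, and the high frequencies mainly outside of it. The two parts can therefore be estimated by disjoint parts of the kinetic energy. We cut the shell into patches on which the dispersion relation is almost linear, as is done in bosonization; see, e.g.,~\cite{BNPSS}.

\subsection{Proof of Theorem~\ref{thm:weak}: the uniform second-order bound}

Let $Q\in\cD$ and $0<\delta<1/8$. We write $h(p)=|p|^2-1$ and $w(p,p')=|h(p)|+|h(p')|$. Constants $C$ depend only on $d$, and constants $C_\delta$ only on $d$ and $\delta$.

\subsubsection*{Step 1. Decomposition of momentum space}

Divide the faces of $[-1,1]^d$ into small equal cubes and project these radially. This partitions $S^{d-1}$ into finitely many patches $S_\alpha$. We take the cubes so small that there are unit vectors $v_\alpha$ with $\omega\cdot v_\alpha\geq1-\delta$ for all $\omega\in S_\alpha$. The $t$-neighborhood in $S^{d-1}$ of the boundaries of the patches has measure at most $C_\delta t$.

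Let $N\geq2$ be an integer, to be chosen large depending on $d$ and $\delta$ only. The annuli $\{\Lambda/N<|k|\leq N\Lambda\}$ with $\Lambda=N^{-2},N^{-4},\dots,N^{-2N}$ are disjoint. We can therefore fix one of these values of $\Lambda$ such that
\begin{equation}\label{eq:pigeon}
\int_{\Lambda/N<|k|\leq N\Lambda}|\widehat V(k)|^2\,dk\leq\frac1N\|V\|_2^2.
\end{equation}
Put $\Sigma=\{|h|\leq\Lambda\}$ and $\Sigma_\alpha=\{p\in\Sigma:p/|p|\in S_\alpha\}$. The function $h(p)\widehat Q(p,p)$ is non-negative. We call $\cT_\alpha$ its integral over $\Sigma_\alpha$ and $\cT_{\rm out}$ its integral over $\R^d\setminus\Sigma$, so that
$$\cT(Q)=\cT_{\rm out}+\sum_\alpha\cT_\alpha.$$

We have
$$\int V\rho_Q=(2\pi)^{-\frac d2}\iint\overline{\widehat V(k)}\,\widehat Q(p+k,p)\,dp\,dk=I_1+I_2+I_3+I_4,$$
where the four terms are the contributions of the following regions:
\begin{enumerate}
\item $p$ and $p+k$ are outside $\Sigma$, on the same side of the Fermi sphere;
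\item $p$ and $p+k$ are outside $\Sigma$, on opposite sides;
\item $p$ and $p+k$ are in the same $\Sigma_\alpha$, and $|k|\leq\Lambda/N$;
\item all the remaining pairs.
\end{enumerate}

\subsubsection*{Step 2. Estimates outside the shell}

The two operators $\1(\pm h>\Lambda)Q\1(\pm h>\Lambda)$ each have a sign, and the sum of their trace norms is at most $\cT_{\rm out}/\Lambda$. Hence
\begin{equation}\label{eq:I1}
|I_1|\leq N^{2N}\|V\|_\infty\,\cT(Q).
\end{equation}
In region (2) we have $|k|\geq\sqrt{1+\Lambda}-\sqrt{1-\Lambda}>\Lambda/N$. By~\eqref{eq:constraint}, the integral of $w|\widehat Q|^2$ over this region is at most $2\cT_{\rm out}$. By Lemma~\ref{lem:Lindhard}, the integral of $1/w$ over $p$, at fixed $k$, is at most $2(2\pi)^d\Psi_d(k)$. Schwarz's inequality gives
\begin{equation}\label{eq:I2}
|I_2|\leq2\,\cT_{\rm out}^{\frac12}\left(\int_{|k|>\Lambda/N}\Psi_d|\widehat V|^2\right)^{\frac12}.
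\end{equation}

\subsubsection*{Step 3. Estimate on one patch}

Fix $\alpha$ and write $p=(p_1,\eta)$ with $p_1=p\cdot v_\alpha$ and $\eta\in\R^{d-1}$. Let $B_\alpha$ be the projection of $\Sigma_\alpha$ on the $\eta$ variable. As $\Lambda\to0$, the set $\Sigma_\alpha$ shrinks to $S_\alpha$, and a projection does not increase area. For large $N$ we thus have $|B_\alpha|\leq(1+\delta)|S_\alpha|$, as well as
$$|\eta|<1\qquad\text{and}\qquad p_1+\sqrt{1-|\eta|^2}\geq2(1-2\delta)\qquad\text{on }\Sigma_\alpha.$$
The function $g(p)=p_1-\sqrt{1-|\eta|^2}$ then has the sign of $h$ on $\Sigma_\alpha$, and $|h|\geq2(1-2\delta)|g|$ there.

Let $Q_\alpha=\1_{\Sigma_\alpha}Q\1_{\Sigma_\alpha}$, and let $Q_{\alpha,t}$ be the operator with kernel $\widehat Q_\alpha(p+tv_\alpha,p'+tv_\alpha)$. On $L^2(\R\times\{|\eta|<1\})$, the operators
$$\1(g>0)-Q_\alpha\qquad\text{and}\qquad\1(g<-t)+Q_{\alpha,t}$$
are non-negative. For $t>0$ their product has finite rank. Its eigenvalues are non-negative, hence so is its trace. This means that
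$$\tr(Q_\alpha Q_{\alpha,t})\leq\tr\big(\1(g>t)-\1(g<-t)\big)Q_\alpha.$$
The left side is even in $t$. Integrating over $t>0$ we obtain
\begin{equation}\label{eq:chiral}
\iint\left|\int_\R\widehat Q_\alpha(p+k,p)\,dp_1\right|^2d\eta\,dk=\int_\R\tr(Q_\alpha Q_{\alpha,t})\,dt\leq2\tr gQ_\alpha\leq\frac{\cT_\alpha}{1-2\delta}.
\end{equation}
The first inequality is a one-body form of the well-known bosonization of a linear dispersion relation~\cite{ML}.

Let $F_\alpha(k)=\int\widehat Q_\alpha(p+k,p)\,dp$. Schwarz's inequality in $\eta\in B_\alpha$ turns~\eqref{eq:chiral} into $\|F_\alpha\|_2^2\leq(1+4\delta)|S_\alpha|\,\cT_\alpha$. It follows that
$$\sum_\alpha\|F_\alpha\|_2\leq\Big((1+4\delta)|S^{d-1}|\sum_\alpha\cT_\alpha\Big)^{\frac12}.$$
For large $N$ and $|k|\leq\Lambda/N$ we have $\sigma=4\Psi_d(0)\leq4(1+4\delta)\Psi_d(k)$. Therefore
\begin{equation}\label{eq:I3}
|I_3|\leq2(1+4\delta)\Big(\sum_\alpha\cT_\alpha\Big)^{\frac12}\left(\int_{|k|\leq\Lambda/N}\Psi_d|\widehat V|^2\right)^{\frac12}.
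\end{equation}

\subsubsection*{Step 4. The remaining pairs}

Let $J(k)$ be the integral of $1/w(p,p+k)$ over those $p$ for which $(p,k)$ is in region (4). At least one of the two momenta lies in $\Sigma$. By symmetry it is enough to estimate the part of $J$ with $p\in\Sigma$.

Write $p=\sqrt{1+s}\,\omega$ with $|s|\leq\Lambda$ and $\omega\in S^{d-1}$, so that
$$h(p+k)=s+|k|^2+2\sqrt{1+s}\,\omega\cdot k.$$
The variable $u=\omega\cdot k/|k|$ has a density bounded by $C(1-u^2)^{-1/2}$. The set of $\omega$ with $|h(p+k)|\leq t$ thus has measure at most $C(t/|k|)^{1/2}$, and
\begin{equation}\label{eq:angular}
\int_{S^{d-1}}\frac{d\omega}{|s|+|h(p+k)|}\leq C\int_0^\infty\frac{(t/|k|)^{\frac12}}{(|s|+t)^2}\,dt\leq\frac C{\sqrt{|s||k|}}.
\end{equation}
Integration over $s$ gives $J(k)\leq C(\Lambda/|k|)^{1/2}$ for all $k\neq0$.

For $|k|\leq\Lambda/N$ we need a better bound, and there are two cases. If $p+k\notin\Sigma$, then $w\geq\Lambda$ and $\Lambda-C|k|\leq|s|\leq\Lambda$. These $p$ contribute at most $C|k|/\Lambda\leq C/N$. If $p+k\in\Sigma$, then $p$ and $p+k$ lie in different patches, so $\omega$ is within $C|k|$ of a boundary. The integral over such $\omega$ is bounded both by $C_\delta|k|/|s|$ and by~\eqref{eq:angular}, hence by the geometric mean $C_\delta|k|^{1/4}|s|^{-3/4}$. These $p$ contribute at most $C_\delta\Lambda^{1/2}\leq C_\delta/N$.

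We have shown that $J\leq CN^{1/2}$ on the annulus in~\eqref{eq:pigeon}, and $J\leq C_\delta N^{-1/2}$ elsewhere. Since $\iint w|\widehat Q|^2\leq2\cT(Q)$ by~\eqref{eq:constraint}, Schwarz's inequality and~\eqref{eq:pigeon} give
\begin{equation}\label{eq:I4}
|I_4|\leq C_\delta N^{-\frac14}\|V\|_2\,\cT(Q)^{\frac12}.
\end{equation}

\subsubsection*{Conclusion}

We fix $N$ so large that Step 3 applies and that the coefficient in~\eqref{eq:I4} is at most $2\delta$. Suppose $\|V\|_\infty\leq\delta N^{-2N}$. We add~\eqref{eq:I1}, \eqref{eq:I2}, \eqref{eq:I3} and~\eqref{eq:I4}, and combine the two middle bounds by Schwarz's inequality. This yields
$$\left|\int V\rho_Q\right|\leq\delta\,\cT(Q)+2A\,\cT(Q)^{\frac12},\qquad A:=(1+4\delta)\left(\int\Psi_d|\widehat V|^2\right)^{\frac12}+\delta\|V\|_2.$$
By Lemma~\ref{lem:smooth},
$$\cE(V)\leq\frac{A^2}{1-\delta}\leq\int(\Psi_d+C\delta)|\widehat V|^2.$$
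Since $\delta$ was arbitrary, the theorem follows.\qed

\subsection{Proof of Corollary~\ref{cor:weak}}

By Taylor's formula,
$$\cE_{\rm sc}(V)=\left(\frac\sigma4+O(\|V\|_\infty)\right)\|V\|_2^2,$$
and the integrand of $\cT_{\rm sc}(\rho)$, including the factor $K_{\rm sc}(d)$, equals $(\sigma^{-1}+O(|\rho|))\rho^2$. Since $\Psi_d\leq\sigma/4$, Theorem~\ref{thm:weak} gives~\eqref{eq:corV}.

For $Q\in\cK$, let $\rho=\rho_Q\1(|\rho_Q|\leq\epsilon\rho_0)$. This function is in $L^2$ by Theorem~\ref{thm:rho}. We take $V=-2\rho/\sigma$ in~\eqref{eq:defE} and~\eqref{eq:weak}. For small $\epsilon$,
$$\cT(Q)\geq\frac2\sigma\|\rho\|_2^2-\cE(V)\geq\frac{1-\delta/2}\sigma\|\rho\|_2^2,$$
and~\eqref{eq:corrho} follows.

Finally, if $|\{V\neq0\}|\leq v$, then $|\widehat V|^2\leq(2\pi)^{-d}v\|V\|_2^2$. At least half of $\int|\widehat V|^2$ therefore comes from $|k|\geq c\,v^{-1/d}$, where $c>0$ depends only on $d$. For $d\geq3$, formula~\eqref{eq:Psi} shows that $\Psi_d$ is strictly decreasing in $|k|$. Hence
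$$\int\Psi_d|\widehat V|^2\leq\left(\frac\sigma4-c'\right)\|V\|_2^2$$
with $c'=c'(d,v)>0$. Theorem~\ref{thm:weak} with $\delta=c'/2$ then gives $\cE(V)\leq\cE_{\rm sc}(V)$ for small $\|V\|_\infty$.\qed

\section{Comparison with the vacuum: Proof of Theorem~\ref{thm:sharp}}\label{sec:proof-sharp}

\subsection{Equivalence with the Lieb-Thirring conjecture}

Assume that~\eqref{eq:LT} holds with $r=1$, and let $Q\in\cD$. By~\eqref{eq:copies}, Lemma~\ref{lem:background} applies with $n=d$, $b=0$, $M=1$, $m(p)=\1(|p|^2\leq\mu)$ and $B=Q$. It gives
$$\tr(-\Delta)Q\geq K_{\rm sc}(d)\int_{\R^d}\left((\rho_0+\rho_Q)^{1+\frac2d}-\rho_0^{1+\frac2d}\right).$$
Subtracting $\mu\tr Q=\mu\int\rho_Q$, we obtain $\cT(Q)\geq\cT_{\rm sc}(\rho_Q)$. Hence $r_d\geq1$ by Lemma~\ref{lem:smooth}, and $\tilde r_d\leq1$ by~\eqref{eq:defE}. The inequality $\tilde r_d\geq1$ follows from~\eqref{eq:second}.

Conversely, let $0\leq\gamma\leq1$ have finite rank, with eigenfunctions whose Fourier transforms lie in $C_c^\infty(\R^d\setminus\{0\})$. For small $\mu$, the operator $Q=\gamma$ belongs to $\cK$. Letting $\mu\to0$ in~\eqref{eq:FLLS}, we obtain~\eqref{eq:LT} with $r=r_d$ for this $\gamma$, and then for all $\gamma$ by approximation. In particular $r_d\leq1$. This proves (i).

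\subsection{The two-dimensional case}

The lower bound in (ii) is Theorem~\ref{thm:rho}. The infimum $K_{\rm GN}$ is attained at a smooth positive solution of $-\Delta u+c_1u=c_2u^3$, with $c_1,c_2>0$, which decays exponentially together with its gradient~\cite{Weinstein,BL}. A normalized Gaussian has quotient $2\pi$ and solves no such equation. Thus $K_{\rm GN}<2\pi$.

We now replace a large piece of the sea by a crystal of the same mean density. Let $u\in C_c^\infty((0,L)^2)$ be real with $\|u\|_2=1$, and take $\rho_0=L^{-2}$, so that $\mu=4\pi L^{-2}$. Let $0\leq\chi\leq1$ be smooth, equal to $0$ on $[0,nL]^2$ and to $1$ at distance at least $1$ from this square, with $|\nabla\chi|$ bounded uniformly in $n$. The operator
$$\gamma=\chi\Pi^-\chi+\sum_{a\in L\{0,\dots,n-1\}^2}|\tau_au\rangle\langle\tau_au|$$
satisfies $0\leq\gamma\leq1$. Put $Q=\gamma-\Pi^-$. An operator $f(x)g(-i\nabla)$ is trace-class when $f$ and $g$ are bounded with compact support~\cite[Thm.~4.5]{Simon}. Hence $Q$ and $\Delta Q$ are trace-class, and $Q\in\cK$. From the kernel we compute
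$$\tr(-\Delta-\mu)(\chi\Pi^-\chi-\Pi^-)=2\pi\rho_0^2\int(1-\chi^2)+\rho_0\int|\nabla\chi|^2.$$
It follows that
$$\cT(Q)=n^2\left(\int|\nabla u|^2-\frac{2\pi}{L^2}\right)+O(n),\qquad\int\rho_Q^2=n^2\left(\int u^4-\frac1{L^2}\right)+O(n).$$
In the limit $n\to\infty$, the first inequality in~\eqref{eq:FLLS} becomes
\begin{equation}\label{eq:cell}
r_2K_{\rm sc}(2)\left(\int u^4-\frac1{L^2}\right)\leq\int|\nabla u|^2-\frac{2\pi}{L^2}.
\end{equation}

We take for $u$ a fixed optimizer for $K_{\rm GN}$, centered in the square, cut off near the boundary and normalized. For some $c>0$, the right side of~\eqref{eq:cell} is then
$$K_{\rm GN}\left(\int u^4-\frac1{L^2}\right)-\frac{2\pi-K_{\rm GN}}{L^2}+O(e^{-cL}).$$
For large $L$ the bracket is positive and the sum of the last two terms is negative. Therefore $r_2K_{\rm sc}(2)<K_{\rm GN}$, which completes the proof of Theorem~\ref{thm:sharp}.\qed

\begin{thebibliography}{99}

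\bibitem{BNPSS}
{\sc N.~Benedikter, P.~T. Nam, M.~Porta, B.~Schlein, and R.~Seiringer}, {\em Optimal upper bound for the correlation energy of a Fermi gas in the mean-field regime}, Comm. Math. Phys., 374 (2020), pp.~2097--2150.

\bibitem{BL}
{\sc H.~Berestycki and P.-L. Lions}, {\em Nonlinear scalar field equations. I. Existence of a ground state}, Arch. Rational Mech. Anal., 82 (1983), pp.~313--345.

\bibitem{DLL}
{\sc J.~Dolbeault, A.~Laptev, and M.~Loss}, {\em Lieb-Thirring inequalities with improved constants}, J. Eur. Math. Soc., 10 (2008), pp.~1121--1126.

\bibitem{FGL}
{\sc R.~L. Frank, D.~Gontier, and M.~Lewin}, {\em The periodic Lieb-Thirring inequality}, arXiv:2010.02981, 2020.

\bibitem{FHJN}
{\sc R.~L. Frank, D.~Hundertmark, M.~Jex, and P.~T. Nam}, {\em The Lieb-Thirring inequality revisited}, J. Eur. Math. Soc., 23 (2021), pp.~2583--2600.

\bibitem{FLLS1}
{\sc R.~L. Frank, M.~Lewin, E.~H. Lieb, and R.~Seiringer}, {\em Energy cost to make a hole in the Fermi sea}, Phys. Rev. Lett., 106 (2011), p.~150402.

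\bibitem{FLLS2}
{\sc R.~L. Frank, M.~Lewin, E.~H. Lieb, and R.~Seiringer}, {\em A positive density analogue of the Lieb-Thirring inequality}, Duke Math. J., 162 (2013), pp.~435--495. Statements are numbered as in arXiv:1108.4246.

\bibitem{LW}
{\sc A.~Laptev and T.~Weidl}, {\em Sharp Lieb-Thirring inequalities in high dimensions}, Acta Math., 184 (2000), pp.~87--111.

\bibitem{LT}
{\sc E.~H. Lieb and W.~E. Thirring}, {\em Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}, in Studies in Mathematical Physics, Princeton University Press, 1976, pp.~269--303.

\bibitem{ML}
{\sc D.~C. Mattis and E.~H. Lieb}, {\em Exact solution of a many-fermion system and its associated boson field}, J. Math. Phys., 6 (1965), pp.~304--312.

\bibitem{RS}
{\sc L.~Read and M.~R. Schulz}, {\em The sharp one-dimensional Lieb-Thirring inequality for the sum of eigenvalues}, arXiv:2609.10478, 2026.

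\bibitem{Rumin}
{\sc M.~Rumin}, {\em Balanced distribution-energy inequalities and related entropy bounds}, Duke Math. J., 160 (2011), pp.~567--597.

\bibitem{Simon}
{\sc B.~Simon}, {\em Trace ideals and their applications}, vol.~35 of London Mathematical Society Lecture Note Series, Cambridge University Press, 1979.

\bibitem{Weinstein}
{\sc M.~I. Weinstein}, {\em Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys., 87 (1983), pp.~567--576.

\bibitem{CDL}
{\em Sharp Lieb-Thirring inequalities via compensated dimensional lifting}, preprint, arXiv:2612.37724, 2026.

\end{thebibliography}

\end{document}
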